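\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{openproblem}[theorem]{Open Problem}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Riemann hypothesis for non-abelian zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{zeros of entire functions, strip decreasing operators, non-abelian zeta functions}
\subjclass[2020]{11M26, 11M41, 14H60, 30C15}

\begin{abstract}
Let $F$ be a global field and let $n\geq2$. Weng defined a zeta function $\zeta_{F,n}(s)$ by means of semistable bundles or lattices of rank $n$, and conjectured that all of its zeros lie on the line $\re s=1/2$. We prove this for every curve over a finite field, in every rank. For number fields we prove it unconditionally for all but finitely many pairs $(F,n)$: it holds if $n\leq3$, if $n\geq60$, or if the discriminant satisfies $|d_F|\geq10^{60}$. For every number field and every $n\geq 2$, all but finitely many zeros are simple and on the line. The proofs treat $\zeta_{F,n}$ as a perturbation of the image of the ordinary xi function of $F$ under a strip decreasing operator.
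\end{abstract}

\maketitle

\section{Introduction}

Operators that push the zeros of an entire function toward a line were introduced with zeta functions in mind. P\'olya~\cite{Polya} and de~Bruijn~\cite{dB} showed that adding two suitable translates of a function narrows the strip containing its zeros, and Cardon~\cite{Cardon} and Br\"and\'en and Chasse~\cite{BC} studied general operators with this property. In this paper we use the same principle to prove Riemann hypotheses for the non-abelian zeta functions of global fields. Our main results are Theorems~\ref{thm:curves} and~\ref{thm:fields}. To state them we first define these zeta functions and recall how they are expressed through the ordinary one.

\begin{definition}[Rank $n$ zeta function \cite{Weng,WZ2}]
If $F$ is the function field of a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$, let
\[
 \zeta_{F,n}(s)=q^{n(g-1)s}\sum_V\frac{q^{h^0(V)}-1}{|\operatorname{Aut}V|}\,q^{-s\deg V}\qquad(\re s>1),
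\]
where $V$ runs over the isomorphism classes of semistable bundles of rank $n$ and degree divisible by $n$. If $F$ is a number field of discriminant $d_F$, let
\[
 \zeta_{F,n}(s)=|d_F|^{ns/2}\int\big(e^{h^0(V)}-1\big)e^{-s\deg V}\,dV\qquad(\re s>1),
\]
where the integral is over the moduli space of semistable $\mathcal O_F$-lattices of rank $n$ and $e^{h^0(V)}$ is the theta series of $V$.
\end{definition}

For $n=1$ these are the completed Artin and Dedekind zeta functions, up to constant factors.

\begin{definition}[$\xi$, $Z_n$ and $P_n$]
Put $D(w)=1-q^w$ for a function field and $D(w)=-w$ for a number field. Let $Z(u)$ be the constant multiple of $\zeta_{F,1}(u)$ for which $D(1-u)Z(u)\to1$ as $u\to1$, and let
\[
 \xi(u)=D(u)D(1-u)Z(u)/D(1).
\]
Thus $\xi$ is entire, $\xi(1-u)=\xi(u)$ and $\xi(1)=1$. Put $r_1=1$, $r_k=Z(k)$ for $k\geq2$, and $v_k=r_1\cdots r_k$. Define $A_0=1$ and
\begin{equation}\label{eq:A}
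 A_m(w)=\sum_{k=1}^m\frac{v_kA_{m-k}(k)}{D(w+k)}
 =\sum_{k_1+\dots+k_p=m}\frac{v_{k_1}\cdots v_{k_p}}{D(k_1+k_2)\cdots D(k_{p-1}+k_p)D(k_p+w)},
\end{equation}
the last sum being over all compositions of $m$. Finally, let
\begin{equation}\label{eq:Z}
 Z_n(u)=\sum_{j=0}^{n-1}A_j(u-j)\,Z(u-j)\,A_{n-1-j}(1-u+j)
\end{equation}
and $P_n(u)=-D(u)D(n-u)Z_n(u)$. Then $P_n(n-u)=P_n(u)$.
\end{definition}

\begin{lemma}[Mozgovoy--Reineke \cite{MR}, Weng--Zagier \cite{WZ2}, Weng \cite{Weng}]\label{lem:formula}
The function $\zeta_{F,n}(s)$ is a nonzero constant multiple of $Z_n(ns)$. For a function field, $q^{-gu}P_n(u)$ is a polynomial of degree $2g$ in $q^{-u}$. For a number field, $P_n$ is entire and $P_n(n)\neq0$.
\end{lemma}

For function fields, \eqref{eq:Z} is the formula of \cite{WZ2}. For number fields the result is the special uniformity theorem of \cite{Weng}, which is stated in terms of the period
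\[
 \sum_{\pi\in S_n}\ \prod_{k=1}^{n-1}\frac1{\lambda_{\pi(k)}-\lambda_{\pi(k+1)}-1}
 \prod_{\substack{k<l\\ \pi(k)>\pi(l)}}\frac{Z(\lambda_{\pi(l)}-\lambda_{\pi(k)})}{Z(\lambda_{\pi(l)}-\lambda_{\pi(k)}+1)}.
\]
It says that taking residues along $\lambda_i-\lambda_{i+1}=1$ for $i\leq n-2$, setting $\lambda_i-\lambda_n=u-i$, and multiplying by $Z(u)$ gives a nonzero constant multiple of $\zeta_{F,n}(u/n)$.

This translates into \eqref{eq:Z} as in \cite{WZ2}. A word $\pi(1)\cdots\pi(n)$ contributes only if, for each $i\leq n-2$, the letter $i+1$ precedes $i$ or immediately follows it. Such a word consists of increasing runs of consecutive letters, listed in decreasing order, with $n$ placed between two runs or at an end. If the runs have lengths $k_1,k_2,\dots$, the inversions not involving $n$ give $v_{k_1}v_{k_2}\cdots/v_{n-1}$. Adjacent runs of lengths $k,l$ give $-1/(k+l)$. If $j$ letters follow $n$, the inversions involving $n$ give $Z(u-j)/Z(u)$. A run of length $k$ just after $n$ gives $-1/(u-j+k)$, and one just before $n$ gives $-1/(1-u+j+k)$. The total is $Z_n(u)/(v_{n-1}Z(u))$.

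Weng conjectured that all zeros of $\zeta_{F,n}(s)$ lie on the line $\re s=1/2$; see \cite{Weng,WZ1,WZ2}. Our first theorem settles this in positive characteristic. The second reduces the case of number fields, for $n\geq2$, to finitely many functions.

\begin{theorem}\label{thm:curves}
Let $F$ be the function field of a curve over a finite field and let $n\geq2$. Then all zeros of $\zeta_{F,n}(s)$ lie on the line $\re s=1/2$. They are simple if $g\geq2$.
\end{theorem}

\begin{theorem}\label{thm:fields}
Let $F$ be a number field and let $n\geq2$.
\begin{enumerate}
\item[(a)] All but finitely many zeros of $\zeta_{F,n}(s)$ are simple and lie on $\re s=1/2$.
\item[(b)] All zeros of $\zeta_{F,n}(s)$ are simple and lie on $\re s=1/2$ if
\[
 n\leq3,\qquad\text{or}\qquad n\geq60,\qquad\text{or}\qquad |d_F|\geq10^{60}.
\]
\end{enumerate}
Therefore, by Hermite's theorem, the conjecture holds for all but finitely many pairs $(F,n)$ with $n\geq2$.
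\end{theorem}

Theorem~\ref{thm:fields} assumes no unproved hypothesis on the Dedekind zeta function. We do not settle the remaining pairs, which include $F=\Q$ with $6\leq n\leq59$.

As far as we know, the earlier results are the following. For $F=\Q$ the conjecture was proved for $n=2$ by Lagarias and Suzuki~\cite{LS}, for $n=3$ by Suzuki~\cite{Suzuki}, and for $n=4,5$ by Ki~\cite{Ki}. Weng extended the case $n=2$ to all number fields. For $F=\Q$, the fact that all but finitely many zeros are on the line comes from the work of Ki, Komori and Suzuki~\cite{KKS} and of Weng~\cite{Weng}. For curves, Weng and Zagier~\cite{WZ1} proved the conjecture in genus one for all $n$. Rank two is due to Yoshida, and rank three is treated by Weng; see \cite{Weng3} for both. Shi~\cite{Shi} has an asymptotic result in genus two. The device of writing $P_n(u)$ as $E(u)+E(n-u)$ and looking for a dominant term in $E$ comes from these papers. What we add is control of $E$ down to the real axis, uniformly in the field and the rank.

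Section~\ref{sec:heur} describes the idea of the proofs. Sections~\ref{sec:curves} and~\ref{sec:fields}, which are independent of each other, prove the two theorems. Section~\ref{sec:ex} contains examples and Section~\ref{sec:q} some open problems.

\section{Some heuristics}\label{sec:heur}

Both proofs rest on P\'olya's observation, which we need in the following form. We assume that $\xi$ is nonconstant, which excludes only curves of genus zero.

\begin{lemma}[P\'olya]\label{lem:polya}
Let $t_j(u)=\xi(u-j)/\xi(u)$, where $j\geq1$. Then $|t_j(u)|<1$ for $\re u>(j+1)/2$.
\end{lemma}

\begin{proof}
We have $|\xi(u-j)|=|\xi(u')|$, where $u'=j+1-\bar u$ is the mirror image of $u$ in the line $\re u=(j+1)/2$. Every zero of $\xi$ has real part less than $1$, so it is closer to $u'$ than to $u$. The function $\xi$ is even about $1/2$ and has order one. Hence its Hadamard product, with $\rho$ and $1-\rho$ paired, has no exponential factor, and the lemma follows.
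\end{proof}

Suppose that $v_m$ is much larger than the products $v_lv_{m-l}$. Then the terms $j=0$ and $j=n-1$ should dominate in \eqref{eq:Z}. For a number field this gives
\[
 P_n(u)\approx v_{n-1}\left(\frac{\xi(u)}{u-1}-\frac{\xi(u-n+1)}{u-n+1}\right).
\]
Apart from the denominators, this is a sine operator of the kind in \cite[Section~3]{Cardon} applied to $\xi$. Its shift $(n-1)/2$ is large enough to collapse the whole critical strip onto a line. That is why no Riemann hypothesis for $\xi$ is needed. Lemma~\ref{lem:polya} also bounds the neglected translates of $\xi$. The difficulties are that the individual terms have poles on and near the critical line, and that $v_m$ need not dominate when $F$ and $m$ are small.

In rank three we also use the Schwarz--Pick lemma at a pair of conjugate points. If $t$ is holomorphic, bounded by $1$ and real on the real axis, either in $|\omega|<1$ or in $\re u>1$, then
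\begin{equation}\label{eq:SP}
 |\im t|\leq(1-|t|^2)\frac{|\im\omega|}{1-|\omega|^2},\qquad\text{respectively}\qquad
 |\im t|\leq(1-|t|^2)\frac{|\im u|}{2(\re u-1)}.
\end{equation}

\section{Proof of Theorem~\ref{thm:curves}}\label{sec:curves}

There are no zeros if $g=0$, and the case $g=1$ is the theorem of Weng and Zagier~\cite{WZ1}. Assume $g\geq2$. By Weil's theorem,
\begin{equation}\label{eq:weil}
 \xi(u)=\prod_{i=1}^g\frac{q^u+q^{1-u}-a_i}{q+1-a_i},\qquad -2\sqrt q\leq a_i\leq2\sqrt q .
\end{equation}
Write $x=q^u$ and $y=q^{n-u}$. For $n=2$ we have
\[
 P_2=(q-1)\xi(u)\frac{1-\omega t_1}{1-\omega},\qquad \omega=q/x.
\]
Since $\omega t_1$ is a finite Blaschke product in $\omega$, the zeros are simple and satisfy $|\omega|=1$. From now on $n\geq3$.

We first measure how strongly $v_m$ dominates.

\begin{lemma}[Growth]\label{lem:growth}
The ratios $r_{k+1}/r_k$, for $k=1,2,\dots$, are at least
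\begin{equation}\label{eq:list1}
 1.18,\ 0.75,\ 1.3,\ 1.6,\ 1.8,\ 1.8,\ \dots.
\end{equation}
If $q\geq3$, they are at least
\begin{equation}\label{eq:list2}
 4/3,\ 5/4,\ 2.2,\ 2.2,\ \dots.
\end{equation}
\end{lemma}

\begin{proof}
Let $X_k=q^k+q^{1-k}$. We claim that
\[
 \frac{\xi(k+1)}{\xi(k)}\geq\left(\frac{X_{k+1}+X_1/2}{X_k+X_1/2}\right)^2 .
\]
The function $a\mapsto\log\big((X_{k+1}-a)/(X_k-a)\big)$ is increasing and convex. A curve of genus two has at most $2(q+1)$ rational points, so $a_1+a_2\geq-X_1$, and Jensen's inequality gives the claim. For $g\geq3$ it follows from $a_i\geq-X_1$ by integrating $3/(X+X_1)\geq2/(X+X_1/2)$ over $[X_k,X_{k+1}]$.

Put $d_k=X_k/X_1-1$, so that $r_k=\frac{q-1}{q+1}\xi(k)/d_k$ for $k\geq2$. The claim gives
\[
 r_2\geq\frac{q-1}{q+1}\cdot\frac{(1+2d_2/3)^2}{d_2},\qquad
 \frac{r_{k+1}}{r_k}\geq\frac{(1+(\mu-1)\nu)^2}{\mu}\quad(k\geq2),
\]
where $\mu=d_{k+1}/d_k\geq q$ and $\nu=2d_k/(3+2d_k)$. The last bound increases with $\nu$, and also with $\mu$ when $\nu(\mu+1)\geq1$.

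For $q\geq3$ we get $r_2\geq\frac12\cdot\frac83$. Also $\nu\geq8/17$ for $k=2$ and $\nu\geq0.79$ for $k\geq3$. This proves \eqref{eq:list2}, which implies \eqref{eq:list1}. For $q=2$ the first five bounds exceed $1.185$, $0.754$, $1.307$, $1.637$, $1.815$, and $\nu\geq0.93$ for $k\geq6$.
\end{proof}

Let $\eps_{m,l}=v_lv_{m-l}/v_m=\prod_{i=1}^lr_i/r_{m-l+i}$, so that $\eps_{m,l}=\eps_{m,m-l}$. The lemma gives the following upper bounds, listed for $1\leq l\leq m/2$.
\[
\begin{array}{c|l|l}
m&\text{all }q&q\geq3\\ \hline
2&0.848&0.75\\
3&1.130&0.6\\
4&0.870,\ 1.159&0.273,\ 0.219\\
5&0.544,\ 0.558&0.124,\ 0.046\\
6&0.302,\ 0.194,\ 0.149&\\
7&0.168,\ 0.060,\ 0.029&
\end{array}
\]
For $m\geq8$ we have $\eps_{m,2}\leq0.019$, and $\eps_{m,l+1}\leq\eps_{m,l}/1.6$ for $2\leq l\leq m/2-1$. Therefore
\begin{equation}\label{eq:epstail}
 \eps_{m,1}\leq0.168,\quad \sum_{2\leq l\leq m/2}\eps_{m,l}\leq0.089\quad(m\geq7),\qquad
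 \sum_{l=1}^{m-1}\eps_{m,l}\leq2.21\quad(m\geq5).
\end{equation}

For $m\geq1$ define $S_m$ by $S_m(q^{w+m})=(1-q^{w+m})A_m(w)$. Then \eqref{eq:A} becomes
\begin{equation}\label{eq:S}
 S_m(y)=v_m-\sum_{l=1}^{m-1}w_{m,l}\,G_l(y),
\end{equation}
where
\[
 w_{m,l}=\frac{v_{m-l}S_l(q^m)}{q^m-1},\qquad
 G_l(y)=\frac{y-1}{yq^{-l}-1}=q^l+\frac{q^l(q^l-1)}{y-q^l}.
\]
When $q=2$ we abbreviate $v=v_2$. In that case \eqref{eq:list1} and \eqref{eq:S} give
\begin{equation}\label{eq:q2}
 v\geq1.18,\qquad v_3\geq0.75v^2,\qquad v_4\geq0.975\,v\,v_3,
\end{equation}
\begin{equation}\label{eq:S16}
 S_2(8)=v-\tfrac79,\qquad S_2(16)=v-\tfrac57,\qquad S_3(16)=v_3-\tfrac{50}{49}v+\tfrac59\leq v_3-0.549v .
\end{equation}

\begin{lemma}[Positivity]\label{lem:pos}
For all $m\geq1$:
\begin{enumerate}
\item[(a)] $w_{m,l}\geq0$, and $0\leq S_m(y)\leq v_m$ for real $y\geq q^{m+1}$;
\item[(b)] $\im S_m(y)\leq0$ if $\im y<0$;
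\item[(c)] $|S_m(y)|\leq v_m$ if $|y|\geq q^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a) by induction. The inductive hypothesis gives $w_{m,l}\geq0$. So $S_m$ is nondecreasing and at most $v_m$ on $[q^{m+1},\infty)$, and
\[
 1-\frac{S_m(q^{m+1})}{v_m}\leq\frac{q^{m+1}-1}{q^m-1}\sum_{k=1}^{m-1}\frac{\eps_{m,k}}{q^{k+1}-1}.
\]
If $q\geq3$, the right side is at most $1.16\,(q+\frac14)\cdot\frac9{8q(q-1)}<1$. If $q=2$, it is at most $\frac79\cdot0.848$ for $m=2$ and at most $\frac{63}{31}\cdot0.558\cdot\frac23<1$ for $m\geq5$.

For $q=2$ and $m=3$, we have $S_3(16)\geq0.75v^2-\frac{50}{49}v+\frac59>0$. For $q=2$ and $m=4$, \eqref{eq:S16} gives $S_3(16)/v_4\leq(r_3-0.549)/(1.3r_3^2)\leq0.351$. Hence
\[
 1-S_4(32)/v_4\leq\tfrac{31}{15}\big(0.870/15+1.159/7+0.351/3\big)<1 .
\]
This proves (a), and (b) follows from \eqref{eq:S}. For (c), write
\begin{equation}\label{eq:Sinf}
 S_m(y)=S_m(\infty)-\sum_l w_{m,l}\,(G_l(y)-q^l),\qquad S_m(\infty)=v_m-\sum_l w_{m,l}\,q^l\geq0,
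\end{equation}
and note that $|G_l(y)-q^l|\leq q^l$ when $|y|\geq2q^l$.
\end{proof}

We now restrict to the critical line $\re u=n/2$. There
\[
 x=Ye^{i\theta},\qquad y=\bar x,\qquad Y=q^{n/2}.
\]
We take $0\leq\theta\leq\pi$ and put $\Delta=|1-e^{i\theta}|$. The terms $j$ and $n-1-j$ of \eqref{eq:Z} are complex conjugates. Hence
\[
 P_n=2\re(E_0W),\qquad E_0=\frac{(q-1)\xi(u)}{1-q/x},\qquad W=S_{n-1}(y)-U,
\]
where
\begin{equation}\label{eq:U}
 U=\sideset{}{'}\sum_{1\leq j\leq(n-1)/2}S_j(x)\,S_{n-1-j}(y)\,h_j,\qquad
 h_j=\frac{(1-q/x)\,t_j}{(xq^{-j}-1)(1-q^{j+1}/x)} .
\end{equation}
The prime means that a term with $j=(n-1)/2$ is halved.

If $a_i=2\sqrt q\cos\phi$ and $R=q^{(n-1)/2}$, then
\[
 |q^u+q^{1-u}-a_i|^2=q\prod_\pm\big(R+R^{-1}-2\cos(\theta\pm\phi)\big).
\]
Replacing $u$ by $u-j$ replaces $R$ by $Rq^{-j}$. Therefore
\begin{equation}\label{eq:kappa}
 |t_j|\leq\kappa_j^{\,g},\qquad \kappa_j=\frac{Rq^{-j}+R^{-1}q^j+2}{R+R^{-1}+2}<1 .
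\end{equation}
In the range $j\leq(n-1)/2$, the number $\kappa_j$ decreases in each of $j$, $n$ and $q$. By \eqref{eq:weil}, a continuous argument of $E_0$ runs from $0$ at $\theta=0$ to $g\pi$ at $\theta=\pi$. Each factor of $\xi$ turns at a rate at most $(R+1)/(R-1)$, and $\arg(1-q/x)\geq0$. So
\begin{equation}\label{eq:phase}
 \arg E_0\leq g\,\theta\,(R+1)/(R-1).
\end{equation}

\begin{lemma}[Sign changes]\label{lem:sign}
The conclusion of Theorem~\ref{thm:curves} holds under any one of the following hypotheses.
\begin{enumerate}
\item[(a)] $W$ is finite and nonzero on an interval $[\theta_0,\pi]$ and positive at $\pi$, and the continuous argument of $E_0W$ that equals $g\pi$ at $\pi$ is less than $\pi/2$ at $\theta_0$.
\item[(b)] $n$ is odd and $\re S_{n-1}(y)>|U|$ for all $\theta$.
\item[(c)] $n\geq6$ is even and $\re S_{n-1}(y)>2|U|$ whenever $1/\Delta\leq1.4g$.
\end{enumerate}
\end{lemma}

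\begin{proof}
In case (a), the argument takes a value in $(-\pi/2,\pi/2)$ and afterward the values $\pi,2\pi,\dots,g\pi$. So $P_n$ changes sign $g$ times in $(0,\pi)$. With their conjugates, these are all $2g$ zeros of the polynomial in Lemma~\ref{lem:formula}. Hypothesis (b) implies (a) with $\theta_0=0$.

In case (c), let $\theta_0$ be the first point where $\arg E_0=\pi/3$. Since $R\geq4\sqrt2$, \eqref{eq:phase} gives $\theta_0\geq0.732/g$. So $1/\Delta\leq1.4g$ and $\re W>0$ on $[\theta_0,\pi]$. By Lemma~\ref{lem:pos}(b), $\re(e^{i\pi/3}W)\geq\frac12\re S_{n-1}(y)-|U|>0$. Thus (a) holds.
\end{proof}

\begin{lemma}\label{lem:general}
Theorem~\ref{thm:curves} holds if $n\geq7$, and also if $q\geq3$ and $n\geq5$.
\end{lemma}

\begin{proof}
Put $\lambda_l=|Yq^{-l}-1|$ for $l\neq n/2$, and $\lambda_{n/2}=1/2.8$. Let
\[
 c_m=\frac{Y+1}{q^m-1}\sum_{l=1}^{m-1}\frac{\eps_{m,l}}{\lambda_l},\qquad
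 B=\Big(1+\frac qY\Big)\sideset{}{'}\sum_{1\leq j\leq(n-1)/2}\frac{\eps_{n-1,j}\,\kappa_j^2\,C_{n-1-j}}{\lambda_j\lambda_{n-1-j}},
\]
where $C_m=1$ for $m\leq n/2$ and $C_m=1+c_m$ otherwise. We claim that
\[
 \re S_{n-1}(y)\geq(1-c_{n-1})v_{n-1},\qquad |U|\leq Bv_{n-1},
\]
where for even $n$ we assume $1/\Delta\leq1.4g$.

The first bound follows from \eqref{eq:S}, because $|G_l(y)|\leq(Y+1)/\lambda_l$ for $l\neq n/2$ and $\re G_{n/2}(y)=(Y+1)/2$. The second follows from \eqref{eq:S}, \eqref{eq:U}, \eqref{eq:kappa} and Lemma~\ref{lem:pos}(c). When $n$ is even, each term of the resulting estimate contains at most one factor $1/\Delta$. Since $\kappa_j\leq2/3$ for $n\geq6$, this factor is absorbed by
\begin{equation}\label{eq:absorb}
 \kappa_j^{\,g}/\Delta\leq1.4\,g\,\kappa_j^{\,g}\leq2.8\,\kappa_j^2 .
\end{equation}

By Lemma~\ref{lem:sign}, it suffices to show that $c_{n-1}+B<1$ for odd $n$ and $c_{n-1}+2B<1$ for even $n$. With the $\eps_{m,l}$ replaced by their upper bounds, $c_{n-1}$ and $B$ decrease in $q$. Substituting the tabulated values gives
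\[
\begin{array}{c|ccc}
 &q\geq3,\ n=5&q\geq3,\ n=6&q\geq2,\ n=7\\ \hline
c_{n-1}\leq&0.21&0.05&0.33\\
B\leq&0.11&0.02&0.48
\end{array}
\]

Now let $n\geq8$. Then $q/Y\leq1/8$, $\kappa_1^2\leq0.342$, $\lambda_1\lambda_{n-2}\geq5.25$, and $1/\lambda_l\leq3.42$ for all $l$. For $j\geq2$ we have $\kappa_j^2\leq0.15$, and $1/(\lambda_j\lambda_{n-1-j})$, halved for the middle term, is at most $3$. By \eqref{eq:epstail},
\[
 c_{n-1}\leq\tfrac{17}{127}\cdot3.42\cdot0.52<0.24,\qquad B\leq0.058\max_mC_m .
\]
For $m>n/2$, \eqref{eq:epstail} also gives $c_m\leq0.77\cdot3.42\cdot2.21<5.9$ if $n$ is odd, and $c_m\leq0.55\cdot2.8\cdot2.21<3.5$ if $n$ is even. So $B<0.41$ in the first case and $B<0.27$ in the second.
\end{proof}

The remaining cases need the exact form of $S_2$ and $S_3$. We use repeatedly that, for $l\neq n/2$, the function $G_l$ maps $|y|=Y$ onto the circle whose diameter joins $G_l(-Y)$ and $G_l(Y)$.

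\begin{lemma}
Theorem~\ref{thm:curves} holds for $n=3$ and $n=4$.
\end{lemma}

\begin{proof}
Let $n=3$, $\omega=q/x$ and $t=t_1$. Then $|\omega|^2=1/q$ and
\[
 W=b+\frac{1-\frac{q+1}2\,t\omega}{(q+1)(1-q\omega)},\qquad b=v_2-\frac q{q^2-1}>\frac12 .
\]
If $\re\omega\leq1/q$, then $\re\big(1/(1-q\omega)\big)\geq0$ and $|1-q\omega|^2\geq q-1$. So $\re W\geq b-1/(2\sqrt2)>0$. If $\re\omega>1/q$, then \eqref{eq:SP} gives
\[
 |\im(t(1-\omega))|\leq(1-|t|^2+|t|)\,|\im\omega|\leq\tfrac54|\im\omega|.
\]
For $\theta>0$ we have $\im\omega<0$ in this range, and therefore
\[
 (q+1)|1-q\omega|^2\im W=q\im\omega+\tfrac{q+1}2\im(t(1-\omega))<0 .
\]
Thus $W$ avoids $(-\infty,0]$ for $0<\theta\leq\pi$ and has negative argument for small $\theta$. Lemma~\ref{lem:sign}(a) applies with $\theta_0$ small.

Let $n=4$, and put $s=S_2(q^3)=v_2-(q^3-1)/(q^2-1)^2$. We have $\re G_1(y)\leq q+1$ and $2G_2(y)=q^2+1+i(q^2-1)\cot(\theta/2)$. So $\re S_3(y)\geq a$ and $\im S_3(y)\leq-\frac b2\cot(\theta/2)$, where now
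\[
 a=v_3-\frac{(q+1)v_2+(q^2+1)s/2}{q^3-1},\qquad b=\frac{(q^2-1)s}{q^3-1}.
\]
We check below that $a>b/2>0$. Consequently
\[
 \Delta^2|S_3(y)|^2\geq b^2+(a^2-b^2/4)\Delta^2,\qquad\text{while}\qquad \Delta|U|\leq\kappa_1^2|S_2(y)|/q .
\]

If $q\geq3$, then \eqref{eq:list2} gives $a\geq(\frac53-\frac9{26})v_2>b$ and $qb\geq\frac{12}{13}s\geq0.64v_2$. On the other hand $\kappa_1^2|S_2(y)|\leq0.35v_2$.

If $q=2$, then \eqref{eq:q2} gives $b=3s/7\geq0.172$ and $a-b/2=v_3-v+\frac49\geq0.3087$. So $a^2-b^2/4\geq0.148$. Also $\kappa_1^2\leq0.633$ and $|G_1(y)-3|\leq2\Delta$, whence $|S_2(y)|\leq v-1+2\Delta/3\leq s+2\Delta/3$. By the Cauchy--Schwarz inequality,
\[
 \Delta|U|\leq0.74\,b+0.211\,\Delta\leq0.93\sqrt{b^2+0.148\Delta^2}.
\]

In both cases $|U|\leq0.93|S_3(y)|$ and $-\pi/2<\arg S_3(y)\leq0$. Hence $W\neq0$ and $\arg W\leq\arcsin0.93$. Again Lemma~\ref{lem:sign}(a) applies with $\theta_0$ small.
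\end{proof}

\begin{lemma}
Theorem~\ref{thm:curves} holds for $q=2$ and $n=5,6$.
\end{lemma}

\begin{proof}
Let $n=5$, so that $Y=4\sqrt2$. For $m=2,3$, the value $S_m(y)$ lies in the disk with diameter $[S_m(Y),S_m(-Y)]$, whose center is positive by \eqref{eq:q2}. Therefore
\[
 |S_2(y)|\leq v-0.579,\qquad |S_3(y)|\leq v_3-0.642v+0.307 .
\]
Moreover
\[
 \re S_4(y)\geq v_4-0.17v_3-0.75v\big(v-\tfrac57\big)-\tfrac1{15}S_3(16)\re G_3(y).
\]
Put $d=|y/4-1|\geq\sqrt2-1$. Since $\kappa_1=0.72$ and $\kappa_2=0.64$, we have $|h_1|\leq0.2592/d$ and $|h_2|\leq0.4096\,d^{-2}\sqrt{3/8+d^2/4}$. This gives the following upper bounds.
\[
\begin{array}{c|ccc}
 &\frac1{15}\re G_3(y)&|h_1|&\frac12|h_2|\\ \hline
d\geq0.6&0.26&0.432&0.388\\
d\leq0.6&-0.348&0.626&0.772
\end{array}
\]
Now $|U|\leq|S_3(y)h_1|+\frac12|S_2(y)|^2|h_2|$. Using \eqref{eq:S16} and then \eqref{eq:q2}, we find that in the two ranges $\re S_4(y)-|U|$ is at least
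\begin{align*}
 v_4-0.862v_3-1.14v^2+1.52v-0.41&\geq0.731v^3-1.787v^2+1.52v-0.41,\\
 v_4-0.45v_3-1.53v^2+1.47v-0.26&\geq0.731v^3-1.868v^2+1.47v-0.26,
\end{align*}
respectively. Both cubics exceed $0.07$ at $v=1.18$ and increase from there. So Lemma~\ref{lem:sign}(b) applies.

Let $n=6$, so that $Y=8$. The real parts of $G_1,\dots,G_4$ are at most $7/3$, $7$, $9/2$, $6$. By \eqref{eq:list1}, $v_5\geq1.521v^2v_3$ and $v_5\geq2.704\,v\,r_3^3$. Maximizing over $v$ and $r_3$, and using \eqref{eq:S16}, we get
\[
 v_3\big(v-\tfrac23\big)\leq0.247v_5,\qquad v_3\big(v-\tfrac35\big)\leq0.274v_5,\qquad S_3(16)\leq0.182v_5 .
\]
Since $S_2(32)\leq v-\frac23$,
\[
 \re S_5(y)/v_5\geq1-\tfrac1{31}\big(\tfrac73\cdot0.544+7\cdot0.247+\tfrac92\cdot0.558+6\cdot0.544\big)>0.71 .
\]
Next, $|S_2(x)|\leq v-\frac35$ and $|S_3(y)|\leq v_3$, while \eqref{eq:Sinf} gives $|S_4(y)|\leq v_4+7S_3(16)/(15\Delta)$. Also $|h_1|\leq\kappa_1^{\,g}/2$ and $|h_2|\leq3\kappa_2^{\,g}/(4\Delta)$, with $\kappa_1^2\leq0.438$ and $\kappa_2^2\leq0.277$. If $1/\Delta\leq1.4g$, then \eqref{eq:absorb} yields
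\[
 |U|/v_5\leq0.219\big(0.544+\tfrac7{15}\cdot0.182\cdot2.8\big)+0.274\cdot0.75\cdot0.277\cdot2.8<0.34 .
\]
So Lemma~\ref{lem:sign}(c) applies.
\end{proof}

The last three lemmas cover all $q$ and all $n\geq3$. This proves Theorem~\ref{thm:curves}.

\section{Proof of Theorem~\ref{thm:fields}}\label{sec:fields}

In this section $F$ is a number field. Thus $P_1=\xi$, and $r_k=\xi(k)/(k(k-1))$ for $k\geq2$. We need one standard estimate. Let $\Gamma_{\mathbb R}(u)=\pi^{-u/2}\Gamma(u/2)$. The gamma factor at a complex place is a multiple of $\Gamma_{\mathbb R}(u)\Gamma_{\mathbb R}(u+1)$, and $\Gamma_{\mathbb R}'/\Gamma_{\mathbb R}(\sigma)\geq\frac12\log\frac{\sigma-1}{2\pi}$. For $\sigma\geq8$ the Euler product gives $|\zeta_F'/\zeta_F(\sigma)|\leq0.003\,[F:\Q]$. Hence
\begin{equation}\label{eq:logder}
 \frac{Z'}{Z}(\sigma)\geq\frac12\log|d_F|+\frac12\log\frac{\sigma-1}7\qquad(\sigma\geq8).
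\end{equation}

For small $F$ there is heavy cancellation in \eqref{eq:A}. We therefore replace \eqref{eq:Z} by a recursion in the rank with positive coefficients. Put
\[
 b_m=m\sum_{k=1}^mv_kA_{m-k}(k)=-m\lim_{w\to\infty}wA_m(w).
\]

\begin{lemma}[Recursion in the rank]\label{lem:rec}
For $n\geq2$,
\begin{equation}\label{eq:rec}
 (n-1)P_n(u)=E(u)+E(n-u),\qquad E(u)=\sum_{k=1}^{n-1}\frac{b_{n-k}P_k(u)}{u-k}.
\end{equation}
Moreover $P_m(m)=b_m>0$ for all $m\geq1$, and
\begin{equation}\label{eq:b}
 0\leq mv_m-b_m\leq\sum_{k=1}^{m-1}v_kv_{m-k}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:jost}
 m(w+m)A_m(w)+\sum_{l=1}^mb_lA_{m-l}(w)=0 .
\end{equation}
(This is the recursion familiar from Jost solutions of reflectionless Schr\"odinger operators.) Call the left side $J_m(w)$, with $J_0=0$. It is a rational function with at most simple poles, and it vanishes at infinity. By \eqref{eq:A}, its residue at $w=-k$ is $-v_kJ_{m-k}(k)$, which is zero by induction. This proves \eqref{eq:jost}.

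With $w=u-j$ in each term, \eqref{eq:Z} reads
\[
 P_n(u)=-\sum_{i+j=n-1}(w+j)A_j(w)\,Z(w)\,(1-w+i)A_i(1-w).
\]
Multiply by $n-1=i+j$. By \eqref{eq:jost}, the part with the factor $i$ is $u\sum_lb_lZ_{n-l}(u)=E(u)$. By symmetry, the part with the factor $j$ is $E(n-u)$. This proves \eqref{eq:rec}.

The residue of $Z_m$ at $u=m$ is $\sum_jA_j(m-j)v_{m-j}=b_m/m$, so $P_m(m)=b_m$. By Lemma~\ref{lem:formula} and the positivity of the integral defining $\zeta_{F,m}$, we have $b_m\neq0$, and $Z_m$ has the sign of $b_m$ on $(m,\infty)$. For $m\geq2$, \eqref{eq:Z} and \eqref{eq:logder} show that $uZ_m(u)/Z(u)\to b_{m-1}/(m-1)$ as $u\to+\infty$. So every $b_m$ has the sign of $b_1=1$.

It now follows inductively from \eqref{eq:jost} that, for $l\geq1$, both $A_l(w)$ and $-(w+l)A_l(w)$ are positive and nondecreasing on $w<-l$. The second function tends to $v_l$ as $w\to-l$. Hence $0<A_{m-k}(-m)\leq v_{m-k}/k$ for $1\leq k<m$. Letting $w\to-m$ in \eqref{eq:jost} gives
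\[
 mv_m-b_m=\sum_{k=1}^{m-1}b_kA_{m-k}(-m).
\]
This shows first that $b_k\leq kv_k$ for all $k$, and then that \eqref{eq:b} holds.
\end{proof}

For $k\geq2$ let $f_k(u)=(u-1)P_k(u)/\xi(u)$. This function is holomorphic in $\re u\geq k/2$. It is bounded there by \eqref{eq:Z} and Lemma~\ref{lem:polya}, since $A_m(w)=O(1/|w|)$ for $m\geq1$. Fix $n\geq2$, let $H$ be the half-plane $\re u>n/2$, and let $L$ be its boundary. Then
\[
 E(u)=\frac{\xi(u)}{u-1}\,W(u),\qquad W(u)=b_{n-1}+\sum_{k=2}^{n-1}\frac{b_{n-k}f_k(u)}{u-k},
\]
and $W(u)\to b_{n-1}>0$ as $u\to\infty$ in $H\cup L$.

The function $E$ generally has zeros and poles in $H$, so the Hermite--Biehler theorem does not apply directly. The next lemma is a version of it in which the poles compensate for the zeros.

\begin{lemma}[Counting zeros]\label{lem:count}
All but finitely many zeros of $P_n$ are simple and lie on $L$. There are no exceptions if either
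\begin{enumerate}
\item[(a)] $\re W$ has a positive lower bound on $L\setminus\{n/2\}$, or
\item[(b)] $n$ is odd and $\im W(n/2+i\tau)<0$ for all $\tau>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $E$ has finitely many zeros and poles in $H\cup L$. Let $N$ be the number of its zeros in $H$ minus the number of its poles in $H$. Let $N'$ be the number of zeros of $P_n$ in $H$, plus the number of multiple zeros of $P_n$ on $L$ at which $E$ does not vanish. We claim that $N'\leq N$.

Put $\Theta(u)=E(n-u)/E(u)$, so that $1+\Theta=(n-1)P_n/E=(n-1)f_n/W$. Then $|\Theta|=1$ on $L$, and in $H$ the function $\Theta$ has a finite number $p$ of poles and is bounded near infinity. Multiply $\Theta$ by the finite Blaschke product vanishing at these poles. The Phragm\'en--Lindel\"of principle then shows that $|\Theta|\leq1+o(1)$ at infinity in $H$. So for $\delta>0$ the function $1+\delta+\Theta$ has positive real part on $L$ and on large semicircles. It therefore has exactly $p$ zeros in $H$.

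As $\delta\to0$, each zero of $1+\Theta$ in $H$ attracts as many of these zeros as its multiplicity. A zero $n/2+i\tau_0$ on $L$ of multiplicity $\mu\geq2$ attracts at least one. To see this, write $\Theta(n/2+i\tau)=-e^{i\phi(\tau)}$, where $\phi(\tau)\sim c(\tau-\tau_0)^\mu$ with $c$ real and nonzero. The equation $\phi(\tau)=-i\log(1+\delta)$ then has solutions near $\tau_0$ on both sides of the real axis. Since $1+\Theta=(n-1)P_n/E$, we obtain $N'-N\leq0$. Together with $P_n(n-u)=P_n(u)$, this proves the first assertion.

We compute $N$ from $W$ by the argument principle. Follow $\arg W$ down $L$, starting from the value $0$ at infinity, and let $\vartheta$ be its limit at $n/2$. If $W$ has order $\mu$ at $n/2$, a small indentation and conjugate symmetry give
\[
 \pi N=\vartheta-\mu\pi/2 .
\]
In case (a) there are two possibilities. Either $\mu=0$ and $\vartheta=0$, or $n=2k\geq4$ and $W$ has a simple pole at $k$. In the latter event the residue is $(k-1)b_k^2/\xi(k)>0$, so $\mu=-1$ and $\vartheta=-\pi/2$. Thus $N=0$. In case (b) we have $\vartheta\leq0$ and $\mu\geq0$, so $N\geq N'\geq0$ forces $N=\mu=0$. In both cases $N'=0$ and $E$ has no zero on $L$.
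\end{proof}

This proves Theorem~\ref{thm:fields}(a). It also settles $n=2$, where $W=1$. For $n=3$ we have $W=b_2+(1-t)/(u-2)$ with $t=t_1$. If $u=3/2+i\tau$ and $\tau>0$, then \eqref{eq:SP} gives
\[
 |u-2|^2\im W=-\tau\re(1-t)+\tfrac12\im t\leq-\tau\re(1-t)+\tfrac\tau2(1-|t|^2)=-\tfrac\tau2|1-t|^2<0 .
\]
So Lemma~\ref{lem:count}(b) settles $n=3$. For higher rank we use the following criterion.

\begin{lemma}\label{lem:crit}
Let $m=n-1\geq2$ and $\lambda=v_m^{1/(m-1)}$. Suppose that $\lambda\geq12m$ and that $v_k\leq\lambda^{k-1}$ for $k\leq m$. Then all zeros of $P_n$ are simple and lie on $L$.
\end{lemma}

\begin{proof}
For $k\geq2$ let
\[
 M_k=\sup_{\re u\geq(k+1)/2}|f_k(u)|,\qquad R_k=2\sum_{l=2}^{k-1}b_{k-l}M_l .
\]
Put $w=u-k/2$. On the line $\re w=0$ we have $|u-l|\geq1/2$ unless $l=k/2$, and $|w/(w+1)|\leq\min(1,|w|)$. So on this line \eqref{eq:rec} gives
\[
 \left|\frac{w}{w+1}f_k(u)\right|\leq\frac{2(b_{k-1}+R_k)}{k-1}.
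\]
By the Phragm\'en--Lindel\"of principle the same holds for $\re w\geq0$. Hence $M_k\leq6(b_{k-1}+R_k)/(k-1)$. By \eqref{eq:b}, $b_l\leq l\lambda^{l-1}$ for $l\leq m$. Since $\lambda\geq12m$, induction on $k\leq n$ now gives
\[
 R_k\leq12(k-1)(k-2)\lambda^{k-3},\qquad M_k\leq12\lambda^{k-2}.
\]

On $L$ we have $|\re(f_k(u)/(u-k))|\leq2M_k$ for $2\leq k\leq n-1$. This is clear if $k\neq n/2$. If $k=n/2$, the left side is $|\im f_k(k+i\tau)/\tau|$, and Cauchy's inequality gives $|f_k'|\leq2M_k$ on $L$. Therefore, by \eqref{eq:b},
\[
 \re W\geq b_m-R_n\geq\big(m\lambda-(m-1)-12m(m-1)\big)\lambda^{m-2}>0
\]
on $L\setminus\{n/2\}$. So Lemma~\ref{lem:count}(a) applies.
\end{proof}

\begin{lemma}
The hypotheses of Lemma~\ref{lem:crit} hold if $|d_F|\geq10^{60}$ or if $m\geq59$.
\end{lemma}

\begin{proof}
Since $12e<33$, the inequality $v_m\geq(12m)^{m-1}$ passes from $m-1$ to $m$ whenever $r_m\geq33m$. For $\sigma>1$ we have $\xi'/\xi(\sigma)=\sum_\rho(\sigma-\re\rho)/|\sigma-\rho|^2$. So $\xi'/\xi$ is positive there, and $\xi'/\xi(\sigma)$ divided by $\sigma-1$ is decreasing.

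Suppose $|d_F|\geq10^{60}$. By \eqref{eq:logder},
\[
 \xi'/\xi(\sigma)\geq\tfrac12\min\big(1,(\sigma-1)/7\big)\log|d_F|\qquad(\sigma>1).
\]
Hence $\xi(k+1)/\xi(k)\geq|d_F|^{1/28}>132$ for all $k\geq1$. So $r_k$ is increasing, and $r_k\geq33k$ for $k\geq2$. The second fact gives $\lambda\geq12m$. The first makes $\log v_k$ convex in $k$, which gives $v_k\leq\lambda^{k-1}$.

Now let $F$ be arbitrary. Define $\varrho_1=1$, $\varrho_k=1/(k(k-1))$ for $2\leq k\leq8$, and
\[
 \varrho_k=\frac1{56}\left(\frac{(k-2)!}{6!\,7^{k-8}}\right)^{1/2}\qquad(k\geq8).
\]
The sequence $\eta_k=r_k/\varrho_k$ starts at $1$ and is nondecreasing. Up to $k=8$ this is because $\xi$ increases, and afterward it follows from \eqref{eq:logder}. We have $1/56\leq\varrho_k\leq1$ for $k\leq21$, and $\varrho_k>1$ for $k\geq22$. Also $\varrho_{30}>e^5$, $\varrho_{40}>e^{12}$, $\varrho_{50}>e^{22}$, and $\varrho_{k+1}\geq2\varrho_k$ for $k\geq29$. Thus
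\[
 \log(\varrho_1\cdots\varrho_{59})\geq-20\log56+10(5+12+22)+135\log2>400>58\log(12\cdot59).
\]
Since $\varrho_k\geq33k$ for $k\geq60$, we get $\lambda\geq12m$ for all $m\geq59$.

Finally, consider the sequence
\[
 \max\{0,\log(\varrho_1\cdots\varrho_k)\}+\log(\eta_1\cdots\eta_k).
\]
Its first term is zero for $k\leq21$ and convex for $k\geq8$, so the whole sequence is convex. It vanishes at $k=1$, is at least $\log v_k$ for every $k$, and equals $\log v_m$ at $k=m\geq59$. So $v_k\leq\lambda^{k-1}$ for $k\leq m$.
\end{proof}

This finishes the proof of Theorem~\ref{thm:fields}.

\section{Examples}\label{section:examples}\label{sec:ex}

\begin{example}[A curve of genus two]
Take a curve over $\F_2$ whose zeta function has numerator $1+3T+5T^2+6T^3+4T^4$, and put $X=q^u+q^{n-u}$. Up to constant factors,
\[
 P_2=2X^2+9X+6,\qquad P_3=404X^2+2337X+1400 .
\]
The roots are approximately $-0.81$, $-3.69$ for $P_2$ and $-0.68$, $-5.11$ for $P_3$. They lie in $(-4,4)$ and $(-4\sqrt2,4\sqrt2)$, as Theorem~\ref{thm:curves} requires. Here $r_3\approx0.94$, so $v_3$ is smaller than $v_1v_2$. This illustrates why the low ranks over $\F_2$ needed separate treatment.
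\end{example}

\begin{example}[Rank three]
For a number field, put $\beta=(\xi(2)-1)/2$. Then
\[
 P_3(u)=\frac{\big(\frac12+\beta(u-2)\big)\xi(u)-\xi(u-1)+\big(\frac12-\beta(u-1)\big)\xi(u-2)}{(u-1)(u-2)} .
\]
Our argument for $n=3$ used only Lemma~\ref{lem:polya}, the inequality $\beta>0$, and the fact that this quotient is entire. These hold for any nonconstant real entire function $\xi$ of order less than two with $\xi(1-u)=\xi(u)$, $\xi(1)=1$, and all zeros in $0<\re u<1$. So $\xi\mapsto P_3$ is a nonlinear analogue of the operators in \cite{Cardon}. It carries a strip of zeros onto a line.
\end{example}

\section{Questions for further study}\label{sec:q}

\begin{openproblem}
Settle the pairs $(F,n)$ left open by Theorem~\ref{thm:fields}. We have not optimized the constants $60$ and $10^{60}$. For a given pair, the proof of Lemma~\ref{lem:count} shows that it is enough to verify that $W$ has no zero on $L$ and that $N=0$. This is a computation on a bounded segment of $L$.
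\end{openproblem}

\begin{openproblem}
Determine the $n$ for which $\xi\mapsto P_n$ carries the strip onto a line for every $\xi$ as in the last example.
\end{openproblem}

\begin{openproblem}
Prove analogues of Theorems~\ref{thm:curves} and~\ref{thm:fields} for the zeta functions attached in \cite{KKS,Weng} to other reductive groups and maximal parabolic subgroups.
\end{openproblem}

\end{document}
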